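\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\demo}{\noindent{\sc Proof. }}
\renewcommand{\qed}{\hspace*{\fill}$\square$\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Sbar}{\bar{S}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ttau}{\tilde{\tau}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\begin{document}

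\begin{center}
{\Large\sc Birational cancellation of one variable for surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\footnotetext{2020 {\it Mathematics Subject Classification}: 14E08, 14E07, 14J26, 14N35.}

\begin{abstract}
We prove that, over any field of characteristic zero, a surface whose product with the affine line is rational is itself rational. Equivalently, every one-dimensional split torus in the Cremona group of $\PP^3$ is linearizable. We also prove that the product of any stably rational quartic del Pezzo surface with the affine plane is rational. An irrational one therefore needs exactly two extra variables, which answers a question of Tschinkel and Zhang. Over $\QQ$ this yields explicit irrational threefolds whose product with the line is rational.
\end{abstract}

\section*{Introduction}

Let $k$ be a field of characteristic zero, with algebraic closure $\kb$ and Galois group $\Gamma=\Gal(\kb/k)$. Varieties, birational maps and rationality are understood over $k$. The best known case of Zariski's cancellation problem asks whether the following equivalent statements hold for a given $n$.

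\medskip

$\bullet$ If $K$ is an extension of $k$ such that $K(t)\simeq k(x_0,\ldots,x_n)$, with $t$ an indeterminate, then $K\simeq k(x_1,\ldots,x_n)$.

\smallskip

$\bullet$ If $Y$ is a variety of dimension $n$ and $Y\times\Af^1$ is rational, then $Y$ is rational.

\smallskip

$\bullet$ Every faithful rational action of $\GG_m$ on $\PP^{n+1}$ is conjugate to a linear one in the Cremona group $\Cr_{n+1}(k)$.

\medskip

For $n=1$ they follow from L\"uroth's theorem. For $n=2$ and $k=\kb$ they follow from Castelnuovo's theorem. In both cases the number of added variables is irrelevant.

Over other fields this number matters. Call the {\em level} of a stably rational variety $Y$ the least $r$ for which $Y\times\Af^r$ is rational. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS} found irrational Ch\^atelet surfaces of level at most $3$, and Shepherd-Barron \cite{SB} lowered the bound to $2$. This left two possible values for the level, and left the case $n=2$ undecided. Recently Tschinkel and Zhang \cite{TZ} determined all stably rational quartic del Pezzo surfaces. They bounded the level by $11$, asked for its exact value, and asked for a construction of a variety of level one. Over $\CC$, Gong and Xu \cite{GX} have since shown that the product of a smooth cubic threefold with a line is irrational.

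We prove that the three statements hold for $n=2$ over every field of characteristic zero (Theorem~\ref{main}). We also prove that every stably rational irrational quartic del Pezzo surface has level exactly $2$ (Theorem~\ref{level}). It follows that the statements fail for $n=3$ over $\QQ$.

The obstruction we use belongs to the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blowup theorem \cite{Ir1,Ir2}. In particular, the idea of restricting quantum cohomology to Galois invariant parameters is theirs. Local factors of dimension at least three are used as an obstruction for threefolds in \cite{CKPZ}, where the underlying criterion is attributed to Cai. The use of monodromy in place of the computation of Gromov--Witten invariants appears in \cite{CKK} and \cite{BFGMP}. Our contribution on this side is that the obstruction applies to the product of a line with {\em every} minimal geometrically rational surface of degree at most $4$. The reason is that Weyl groups of types $D_r$ ($r\geq 4$) and $E_r$ have no cubic invariant.

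There are three sections. The first attaches a representation of $\Gamma$ to a geometrically rational threefold and shows that it is a birational invariant. The centers of blowups over $k$ are usually geometrically disconnected, so we derive the required form of Iritani's theorem from the connected case.

The second section computes this representation for the product of a surface $S$ with a line. This gives the cancellation theorem. It also shows that, in degree at most $4$, the field $k(S)(t)$ remembers the nontrivial part of the Galois representation on the Picard group of a minimal model.

The third section gives the upper bound for the level, by an explicit birational map, and closes with examples. We do not treat positive characteristic, nor the case $n=3$ over $\CC$.

\section{A Galois representation attached to a threefold}\label{sec1}

In this section $k$ is finitely generated over $\QQ$ and an embedding $\kb\subset\CC$ is fixed.

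For a smooth projective complex variety $Y$, let $H(Y)$ be the {\em even} part of $H^*(Y,\CC)$. The big quantum product is defined by
\[
(\alpha\star_\tau\beta,\gamma)=\sum_{d,n}\frac{Q^d}{n!}\,
\langle\alpha,\beta,\gamma,\tau,\ldots,\tau\rangle_{0,n+3,d}.
\]
Here $d$ runs over the effective curve classes modulo torsion, and $\tau=\sum\tau^a\phi_a$ is a formal parameter, written in a homogeneous basis of $H(Y)$. The product is commutative and associative, with unit $1$. Its structure constants are homogeneous for the grading
\[
\deg Q^d=2\,c_1(Y)\cdot d,\qquad \deg\tau^a=2-\deg\phi_a .
\]

Suppose that $Y$ is defined over $k$ and is a finite scheme, a curve or a geometrically rational threefold. Then $H(Y)$ is spanned by classes of cycles defined over $\kb$, and $\Gamma$ acts on it through a finite quotient. Gromov--Witten invariants are defined algebraically \cite{Be}. Hence they do not change when an element of $\Gamma$ is applied to the insertions and to the curve class at the same time.

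Let $X$ be a smooth projective geometrically rational threefold over $k$. Write $\bar d$ for the linear form that a curve class $d$ induces on $H^2(X)^\Gamma$. Since there is an invariant ample class, only finitely many effective classes have a given $\bar d$. Let $R_X$ be the ring of finite sums of homogeneous formal series in the monomials $Q^{\bar d}$ and in the coordinates of $H(X)^\Gamma$. It is a domain. Let $F_X$ be an algebraic closure of its fraction field.

Restrict $\tau$ to $H(X)^\Gamma$ and replace $Q^d$ by $Q^{\bar d}$. This produces a finite commutative $F_X$-algebra
\[
A(X)=\bigl(H(X)\otimes F_X,\ \star_\tau\bigr),
\]
on which $\Gamma$ acts by $F_X$-algebra automorphisms. It is a product of local algebras, and $\Gamma$ permutes them.

\begin{Definition}\rm
We denote by $\rho(X)$ the representation of $\Gamma$ on the product of those local factors of $A(X)$ whose dimension is at least $3$.
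\end{Definition}

As $\Gamma$ acts through a finite group, $\rho(X)$ is determined by its character, and we regard it as a complex representation. It is unchanged if $F_X$ is replaced by a larger algebraically closed field.

For $X=\PP^3$ the product at $\tau=0$ is given by $h^4=Q$, so the discriminant of the trace form is a nonzero element of $R_X$. Thus $A(\PP^3)$ is reduced and
\begin{equation}\label{P3}
\rho(\PP^3)=0.
\end{equation}

We next fix notation for blowups, at first over $\CC$. Let $\iota_i:Z_i\to X$, for $1\leq i\leq m$, be disjoint connected smooth subvarieties of the same codimension $r\in\{2,3\}$, with normal bundles $N_i$. Let $\varphi:\tX\to X$ be the blowup of their union, with exceptional divisors $D_i$. Put
\[
\Lambda=\CC[q_1^{\pm1/4},\ldots,q_m^{\pm1/4}],\qquad \deg q_i=2(r-1).
\]
The letter $Q$ is now reserved for $X$. The monomial of a curve class $d$ on $\tX$, respectively on $Z_i$, is replaced by
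\begin{equation}\label{novikov}
Q^{\varphi_*d}\prod_i q_i^{-D_i\cdot d},\qquad\text{respectively}\qquad
Q^{\iota_{i*}d}\,q_i^{-c_1(N_i)\cdot d/(r-1)}.
\end{equation}
The parameter of $\tX$ is written $\ttau$. The space
\[
H'=H(X)\oplus\bigoplus_i H(Z_i)^{\oplus(r-1)}
\]
carries the direct product $\star_\sigma$ of the quantum products of its summands, with parameter $\sigma\in H'$. The classical blowup formula identifies $H(\tX)$ with $H'$ as an $H(X)$-module. A class on $X$ and its pullbacks to $H(\tX)$ and $H'$ are denoted by the same letter.

Iritani gives explicit initial data $\sigma^\circ\in H'\otimes\Lambda$ and $\Psi^\circ\in\Hom(H(\tX),H')\otimes\Lambda[[z]]$ when $m=1$; see \cite[\S5.8]{Ir1} and the proof of \cite[Lemma 10]{Ir2}. We need only their shape, and we use the same formulas for any $m$:
\begin{equation}\label{initial}
\begin{split}
\sigma^\circ&=\Bigl(\sum_i\tau_i^\circ,\ (\varsigma_i^\circ)_i\Bigr),
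\qquad \tau_i^\circ=\iota_{i*}c_i,\quad c_i\in q_i^{-1}H(Z_i)[q_i^{-1}],\\
\Psi^\circ\bigl(\alpha,(\beta_i)_i\bigr)&=
\Bigl(\alpha+\sum_i\iota_{i*}a_i(\iota_i^*\alpha,\beta_i),\ \bigl(b_i(\iota_i^*\alpha,\beta_i)\bigr)_i\Bigr).
\end{split}
\end{equation}
The maps $a_i,b_i$ are $H(Z_i)$-linear. Their entries, as well as $c_i$ and $\varsigma_i^\circ$, are universal expressions in $z$, $q_i$ and the Chern classes of $N_i$. The components of $\varsigma_i^\circ$ in $H^2(Z_i)$ do not involve $q_i$.

The map $\Psi^\circ$ is $H(X)$-linear. It is invertible over $\Lambda[[z]]$ for $m=1$, by {\it loc.\ cit.} Since $\iota_i^*\iota_{j*}=0$ for $i\neq j$, in general it is the composite of the maps attached to the single components, and so it is again invertible.

The product $\star_\sigma$ makes sense for any series $\sigma$ with constant term $\sigma^\circ$. Indeed, the classes $\varsigma_i^\circ$ are handled by the unit and divisor axioms. The classes $\tau_i^\circ$ lie in $H^{\geq4}(X)$, so for dimension reasons they contribute finitely many terms to each coefficient.

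\begin{Definition}\rm
Let $K$ be a ring containing $\Lambda$. A {\em decomposition} of $\varphi$ over $K$ is a pair
\[
\sigma\in H'\otimes K[[Q,\ttau]],\qquad \Psi\in\Hom(H(\tX),H')\otimes K[[z,Q,\ttau]]
\]
which equals $(\sigma^\circ,\Psi^\circ)$ at $Q=\ttau=0$ and satisfies
\begin{align}
z\,\partial_\alpha\Psi+(\partial_\alpha\sigma)\star_\sigma\Psi&=\Psi\circ(\alpha\star_{\ttau})
&&\text{for }\alpha\in H(\tX),\label{flat1}\\
z\,\theta_\xi\Psi+(\theta_\xi\sigma+\xi)\star_\sigma\Psi&=\Psi\circ(\xi\star_{\ttau})
&&\text{for }\xi\in H^2(X).\label{flat2}
\end{align}
Here $\partial_\alpha$ is the derivative in $\ttau$ along $\alpha$, and $\theta_\xi Q^d=(\xi\cdot d)Q^d$.
\end{Definition}

The two equations say that $\Psi$ commutes with the quantum connections. The following is the part of \cite[Theorems 1.1 and 5.18]{Ir1} that we use. We have restricted it to even classes, which is possible because the maps preserve parity \cite[\S2]{Ir2}.

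\begin{Theorem}[Iritani]\label{iritani}
If $m=1$, then $\varphi$ has a decomposition over $\Lambda$. In homogeneous bases, and with $\deg z=2$, all entries of $\sigma$ and $\Psi$ are homogeneous.
\end{Theorem}

To pass to several components we use that a decomposition is determined by its initial data. This principle comes from \cite{KKPY} and \cite{HYZZ}, and we prove the version needed here.

Fix an integral ample class $\omega$ on $X$. Give $Q^d$ the {\em weight} $\omega\cdot d$ and each coordinate of $\ttau$ the weight $1$. Let $\delta$ be the derivation that multiplies a monomial by its weight. Equations (\ref{flat1}) and (\ref{flat2}) imply
\begin{equation}\label{euler}
z\,\delta\Psi+(\delta\sigma+\omega)\star_\sigma\Psi=\Psi\circ\bigl((\ttau+\omega)\star_{\ttau}\bigr).
\end{equation}

\begin{Lemma}\label{unique}
Equation {\rm(\ref{euler})} has at most one solution over $K$ with constant term $(\sigma^\circ,\Psi^\circ)$, and such a solution has coefficients in $\Lambda$. The same holds modulo any ideal generated by monomials in $Q$ and linear forms in $\ttau$.
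\end{Lemma}
\demo
Let $\sigma_n$ and $\Psi_n$ be the parts of weight $n>0$. Modulo $Q$, the product $\star_\sigma$ is the cup product, whatever $\sigma$ is. The part of weight zero of $\omega\star_{\ttau}$ is also the cup product, by the divisor axiom, because $\omega$ has degree zero on the curves contracted by $\varphi$.

Write $\Psi_n=G\Psi^\circ$. As $\Psi^\circ$ commutes with $\omega\cup$, the part of weight $n$ of (\ref{euler}) reads
\[
(nz+\ad\omega)(G)+n\,(\sigma_n\cup)=B,
\]
where $B$ is computed over $\Lambda[[z]]$ from terms of smaller weight. The operator $\ad\omega$ is nilpotent and kills $\sigma_n\cup$. Hence
\[
G+z^{-1}(\sigma_n\cup)=(nz+\ad\omega)^{-1}B .
\]
Since $G$ is a power series in $z$, this determines both $G$ and $\sigma_n$. The assertions follow by induction on $n$, and the argument is the same in the quotient rings.
\qed

\begin{Proposition}\label{several}
For every $m$, the blowup $\varphi$ has a unique decomposition over $\Lambda$.
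\end{Proposition}
\demo
We use induction on $m$. Let $X'$ be the blowup of $Z_1,\ldots,Z_{m-1}$, with parameter $\tau'$, exceptional locus $j:D'\to X'$ and coefficient ring $\Lambda'$. Let $(\sigma',\Psi')$ be the decomposition of $X'\to X$. Let $(\sigma'',\Psi'')$ be the decomposition of $\tX\to X'$ given by Theorem~\ref{iritani}, and write $\sigma''=(\tau'',\varsigma'')$ with $\tau''$ the component in $H(X')$. We make two observations and then compose.

(a) {\em Modulo $Q$, and for $\tau'=\beta\in\iota_{m*}H(Z_m)$, one has $\sigma'=\sigma'^\circ+\beta$ and $\Psi'=\Psi'^\circ$.}

Indeed, modulo $Q$ only curves in the fibers of $D'$ are counted. The class $\beta$ restricts to zero on $D'$, and $\omega$ has degree zero on these curves. So $\beta+\omega$ acts by cup product on both sides of (\ref{euler}). As $\Psi'^\circ$ is $H(X)$-linear, the stated pair is a solution, and Lemma~\ref{unique} applies.

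(b) {\em Put $\ttau=0$ and discard the curve classes of $X'$ that are not contracted in $X$. Then $(\sigma'',\Psi'')$ reduces to its constant term.}

Indeed, let $\omega'$ be ample on $X'$. After this reduction, quantum multiplication by $\omega'$ on $X'$ at the parameter $\tau_m^\circ$ has the form $\omega'\cup+j_*Cj^*$. The operator $C$ on $H(D')$ does not involve $\tau_m^\circ$, because $j^*\tau_m^\circ=0$. On $\tX$ the same formula holds with the same $C$, since the two varieties agree near $D'$ and the curves in the fibers of $D_m$ contribute nothing, by the divisor axiom. On $Z_m$ the product is the cup product.

As $D'$ and $Z_m$ are disjoint, (\ref{initial}) gives $\Psi''^\circ j_*=(j_*,0)$, and shows that the first component of $\Psi''^\circ$ does not change restrictions to $D'$. So the constant pair solves (\ref{euler}), and Lemma~\ref{unique} applies again.

Now rewrite the monomials of $X'$ by (\ref{novikov}), and put $K=\Lambda'((q_m^{-1/4}))$. The class $N\omega-D'$ is ample on $X'$ for large $N$. Thus, among the effective classes $d$ with a given image in $X$, the number $-D'\cdot d$ is bounded below and takes each value finitely often. By homogeneity, $(\sigma'',\Psi'')$ therefore has coefficients in $K$.

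By (b), the value of $\tau''$ at $Q=\ttau=0$ is $\tau_m^\circ$, which is divisible by $q_m^{-1}$. So the substitution $\tau'=\tau''$ converges over $K$, and we may set
\[
\sigma=\bigl(\sigma'(\tau''),\varsigma''\bigr),\qquad
\Psi=\bigl(\Psi'(\tau'')\oplus{\rm id}\bigr)\circ\Psi''.
\]
This pair satisfies (\ref{flat1}) and (\ref{flat2}) by the chain rule. By (a) and (b), its constant term is (\ref{initial}). By Lemma~\ref{unique}, it is unique and has coefficients in $\Lambda$.
\qed

\begin{Theorem}\label{invariant}
The representation $\rho(X)$ is a birational invariant of smooth projective geometrically rational threefolds over $k$.
\end{Theorem}
\demo
By weak factorization over $k$ (\cite{AKMW}, \cite{AT}), two birational smooth projective varieties are joined by blowups and blowdowns of smooth projective $k$-varieties along smooth centers. So it suffices to treat the blowup $\tX\to X$ of a smooth center that is irreducible over $k$.

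The group $\Gamma$ permutes the geometric components $Z_i$ of the center transitively. Let it act accordingly on the $q_i^{1/4}$, and also on curve classes and on cohomology. It preserves the quantum products and the data (\ref{initial}). By uniqueness, it preserves the decomposition $(\sigma,\Psi)$.

Put $\Theta(\alpha)=\partial_\alpha\sigma$, and let $\Psi_0$ be the invertible map $\Psi|_{z=0}$. By (\ref{flat1}),
\begin{equation}\label{conj}
\Theta(\alpha)\star_\sigma\;=\;\Psi_0\circ(\alpha\star_{\ttau})\circ\Psi_0^{-1}.
\end{equation}
Now send $Q^d$ to $Q^{\bar d}$, send every $q_i^{1/4}$ to one variable $q^{1/4}$, and restrict $\ttau$ to $H(\tX)^\Gamma$. Let $R$ be the ring of formal series in these $Q^{\bar d}$ and $\ttau$ over the field $\CC(q^{1/4})$. Let $F$ be an algebraic closure of its fraction field.

After this specialization, $\sigma$ has invariant values and $\Theta$ commutes with $\Gamma$. By (\ref{conj}), the map $\Theta$ is an injective ring homomorphism, hence an isomorphism. This holds over $F$ and also at $Q=\ttau=0$. Denoting by $\tau$ the first component of $\sigma$, we get a $\Gamma$-equivariant isomorphism of algebras
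\begin{equation}\label{split}
\bigl(H(\tX)\otimes F,\star_{\ttau}\bigr)\simeq
\bigl(H(X)\otimes F,\star_\tau\bigr)\times\prod_i\bigl(H(Z_i)\otimes F\bigr)^{r-1}.
\end{equation}
Each $Z_i$ is a point or a connected curve, so $\dim H(Z_i)\leq2$. It remains to check that the first two algebras in (\ref{split}) are scalar extensions of $A(\tX)$ and $A(X)$. That is, we must show that the maps $R_{\tX}\to R$ and $R_X\to R$ are injective.

The first map sends distinct monomials to distinct monomials, because $H^2(\tX)^\Gamma$ is spanned by $H^2(X)^\Gamma$ and $\sum D_i$.

The second map is a composite of two substitutions. One is the translation $\tau=\sum\tau_i^\circ+t$. It is injective on $R_X$, since setting $q^{-1}=0$ recovers the original series. The other is $t=t(\ttau)$. At the origin, $\Theta$ is invertible and equivariant, so it maps $H(\tX)^\Gamma$ isomorphically onto $(H')^\Gamma$. By the formal inverse function theorem, the coordinates of $t$ are then part of a system of formal coordinates on $H(\tX)^\Gamma$. So this substitution is injective too.
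\qed

\section{Cancellation for surfaces}

By a {\em Mori surface} we mean a smooth projective geometrically rational surface which is either a del Pezzo surface of Picard rank $1$, or a conic bundle of Picard rank $2$ over a curve of genus zero. We use two classical results of Manin and Iskovskikh (see \cite{Is}). Every geometrically rational surface is birational to a Mori surface. A Mori surface $S$ with $K_S^2\geq5$ and $S(k)\neq\emptyset$ is rational.

For a Mori surface $S$, put $\Sbar=S_{\kb}$. Let $V(S)$ be the orthogonal complement of the invariant classes in $\Pic(\Sbar)\otimes\CC$. It is a representation of $\Gamma$ without nonzero invariants. Its dimension is $9-K_S^2$ in Picard rank $1$, and $8-K_S^2$ in Picard rank $2$.

The next lemma is based on the Cremona symmetry of Gromov--Witten invariants, as in \cite{GP}.

\begin{Lemma}\label{monodromy}
Let $k$ be as in Section~{\rm\ref{sec1}}, and let $S$ be a Mori surface with $K_S^2\leq4$. Then $V(S)$ is the reflection representation of a Weyl group $W$ of type $D_r$ with $r\geq4$, or of type $E_6$, $E_7$ or $E_8$. Let $W$ act on
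\[
H(S\times\PP^1)=\bigl(V(S)\otimes H(\PP^1)\bigr)\oplus H(S\times\PP^1)^\Gamma
\]
through $V(S)$, and trivially on the second summand. Then $W$ acts on $A(S\times\PP^1)$ by algebra automorphisms.
\end{Lemma}
\demo
Let $S_0$ be the blowup of the complex plane at $n=9-K_S^2$ general points, with standard basis $L,E_1,\ldots,E_n$. Consider the reflections in the classes $E_i-E_j$ and $L-E_i-E_j-E_l$. They correspond to reordering the points and to quadratic transformations. So each of them carries the standard basis to the standard basis of another presentation of $S_0$ as a blowup at $n$ distinct points. The space of ordered $n$-tuples of distinct points is connected. By deformation invariance, these reflections preserve the Gromov--Witten invariants of $S_0\times\PP^1$.

If $S$ has Picard rank $1$, then $S_\CC$ deforms to $S_0$ and $V(S)=K_S^\perp$. The reflections generate the Weyl group of type $D_5$, $E_6$, $E_7$ or $E_8$.

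Suppose that $S$ is a conic bundle, with $r=8-K_S^2\geq4$ singular geometric fibers. Contracting one component in each gives a Hirzebruch surface $\mathbb{F}_e$. Changing one choice changes $e$ by one, so we may take $e$ odd. Deform $\mathbb{F}_e$ to $\mathbb{F}_1$ as a ruled surface, together with the $r$ points. This deforms $S_\CC$ to $S_0$ in such a way that the fiber class becomes $L-E_1$. Then $V(S)=\{K_S,L-E_1\}^\perp$ is spanned by the roots $E_i-E_j$ and $L-E_1-E_i-E_j$ with $i,j\geq2$. They generate a system of type $D_r$.

In both cases $W$ fixes every $\Gamma$-invariant class. So it fixes the parameter $\tau$ and the monomials $Q^{\bar d}$, and hence preserves the product.
\qed

\begin{Lemma}\label{weyl}
Let $W$ be of one of the above types, with reflection representation $V$. Let $W$ act on a finite commutative algebra $A$ over an algebraically closed field of characteristic zero. If $A$ is a sum of copies of $V$ and of the trivial representation, then $W$ fixes every idempotent of $A$.
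\end{Lemma}
\demo
The equivariant polynomial maps $V\to V$ are generated, over the ring of invariants, by the gradients of the basic invariants \cite{So}. For our types no basic invariant has degree $1$ or $3$. So there is no nonzero equivariant quadratic map. In other words, $V$ is not a constituent of $\Sym^2V$.

Let $\Omega$ be the set of primitive idempotents. Its span is the algebra of functions on $\Omega$. If $W$ acts nontrivially on $\Omega$, this span contains a copy of $V$. By the previous paragraph, the square of every function in that copy is $W$-invariant.

Choose a point of $\Omega$ at which evaluation is a nonzero linear form $\ell$ on $V$. Then $(w\ell)^2=\ell^2$, so $w\ell=\pm\ell$, for all $w\in W$. This is impossible, because $V$ is irreducible of dimension greater than $1$.
\qed

The lemma fails in type $A$, as the permutation representation of a symmetric group shows. This is the type that occurs for surfaces of degree at least $5$.

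\begin{Proposition}\label{product}
Let $k$ be any field of characteristic zero, and let $S,S'$ be Mori surfaces with $K_S^2\leq4$ and $K_{S'}^2\leq4$.
\begin{enumerate}
\item[{\rm(i)}] The threefold $S\times\Af^1$ is not rational.
\item[{\rm(ii)}] If $S\times\Af^1$ and $S'\times\Af^1$ are birational, then $V(S)\simeq V(S')$ as representations of $\Gamma$.
\end{enumerate}
\end{Proposition}
\demo
The surfaces, their fibrations and a given birational map descend to a finitely generated subfield $k_0$. Generators of the geometric Picard groups are defined over a finite Galois extension $k_1$ of $k_0$. After replacing $k_0$ by $k\cap k_1$, the map $\Gamma\to\Gal(k_1/k_0)$ is onto. So we may assume that $k$ is finitely generated.

By Lemmas~\ref{monodromy} and \ref{weyl}, every local factor of $A(S\times\PP^1)$ is stable under $W$. Since $\dim V(S)\geq4$, the action of $W$ on a factor of dimension at most $2$ is trivial. Thus the remaining factors contain $V(S)\otimes H(\PP^1)$, and
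\[
\rho(S\times\PP^1)\simeq V(S)^{\oplus2}\oplus(\text{a trivial representation}).
\]
Both assertions now follow from Theorem~\ref{invariant} and (\ref{P3}).
\qed

\begin{Theorem}\label{main}
Let $k$ be a field of characteristic zero and let $S$ be a surface over $k$. If $S\times\Af^1$ is rational, then $S$ is rational.
\end{Theorem}
\demo
The surface $S$ is unirational, hence geometrically rational by Castelnuovo's theorem. We may therefore assume that it is a Mori surface. It has a $k$-point, being unirational over an infinite field. By Proposition~\ref{product}\,(i) we have $K_S^2\geq5$, so $S$ is rational.
\qed

In terms of the Cremona group, this reads as follows.

\begin{Corollary}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item[{\rm(i)}] Every faithful rational action of $\GG_m$ or $\GG_a$ on $\PP^3$ is conjugate in $\Cr_3(k)$ to the standard action on one affine coordinate.
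\item[{\rm(ii)}] Let $\PP^3\dashrightarrow S$ be a dominant map whose generic fiber is a geometrically integral curve of geometric genus zero and odd degree. Then a Cremona map defined over $k$ sends the general fibers to the lines through a point.
\end{enumerate}
\end{Corollary}
\demo
In (i), let $K$ be the field of invariants. By Rosenlicht's theorem \cite{Ro}, the generic orbit is a torsor over $K$, and it is trivial by Hilbert's Theorem 90. In (ii), let $K=k(S)$. The normalized generic fiber is a conic with a divisor of odd degree, so it is $\PP^1_K$.

In both cases $k(\PP^3)=K(t)$, and in (i) we can take the action on $t$ to be standard. By Theorem~\ref{main}, $K=k(u,v)$. The required Cremona map is $(u,v,t)$.
\qed

\section{Quartic del Pezzo surfaces}

The bounds on the level in \cite{BCSS} and \cite{TZ} come from torsors under tori, following the method of Colliot-Th\'el\`ene and Sansuc \cite{CS}. We follow that method too, but with a torus of dimension two. The total space is then described by four bilinear equations, and projection from a point makes these equations linear.

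\subsection{Two variables suffice}

We need three known facts.

\medskip

$\bullet$ If a smooth projective surface $S$ is stably rational, then $\Pic(\Sbar)$ is stably a permutation $\Gamma$-module \cite[Appendice 2.A]{CS}.

\smallskip

$\bullet$ If $S$ is a minimal quartic del Pezzo surface and $\Pic(\Sbar)$ is stably a permutation module, then the image of $\Gamma$ in $W(D_5)$ is isomorphic to $\mathfrak{S}_3$, $C_2\times\mathfrak{S}_3$, $C_3\rtimes C_4$ or $C_3\rtimes\mathfrak{D}_4$, where $\mathfrak{D}_4$ is dihedral of order $8$ (\cite{KST}; see also \cite[Proposition 4.1]{TZ}). We use only that it has a normal subgroup of order $3$.

\smallskip

$\bullet$ Every torus of dimension two is rational \cite[\S4.9]{Vo}.

\begin{Theorem}\label{level}
Let $S$ be a stably rational smooth quartic del Pezzo surface over a field of characteristic zero. Then $S\times\Af^2$ is rational. If $S$ is not rational, its level is exactly $2$.
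\end{Theorem}
\demo
The last assertion follows from the first and Theorem~\ref{main}. Note that $S(k)$ is dense. If $S$ is not minimal, it contracts to a del Pezzo surface of degree at least $5$ with a point, so it is rational. Assume from now on that $S$ is minimal.

\smallskip

{\em Step 1: four triples of lines.} The subgroups of order $3$ of $W(D_5)$ are Sylow subgroups, hence conjugate. So we can choose a standard basis $L,E_1,\ldots,E_5$ of $\Pic(\Sbar)$ such that $\Gamma$ normalizes the group generated by the cycle $c=(E_1E_2E_3)$. Then $\Gamma$ preserves the lattice
\[
M=\ker(1+c+c^2)=\langle E_1-E_2,\ E_2-E_3\rangle .
\]
It also permutes the four $c$-orbits of length three among the sixteen lines. These are the triples $\{L_{a,1},L_{a,2},L_{a,3}\}$, for $a\in\ZZ/4$, where
\[
\begin{array}{ll}
L_{1,i}=E_i, & L_{2,i}=L-E_i-E_4,\\[2pt]
L_{3,i}=L-E_1-E_2-E_3+E_i,\qquad & L_{4,i}=L-E_i-E_5.
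\end{array}
\]
The class of $L_{a,i}-L_{a,j}$ is $(-1)^{a+1}(E_i-E_j)\in M$.

For fixed $a$, the three divisors $L_{a,i}+L_{a+1,i}$ are fibers of one conic fibration $\pi_a:\Sbar\to\PP^1$. Normalize $\pi_a$ so that they lie over $0,1,\infty$ for $i=1,2,3$. The four fibrations are distinct. So we can choose $p\in S(k)$ outside the lines, with
\begin{equation}\label{general}
\pi_1(p)\neq\pi_2(p),\qquad \pi_1(p)\neq\pi_4(p).
\end{equation}

{\em Step 2: a map to $(\PP^2)^4$.} Let $\mathcal{D}$ be the group of divisors on $\Sbar$ whose support avoids $p$. Let $U$ be the group of rational functions on $\Sbar$ that are regular at $p$ with value $1$. There is an exact sequence of $\Gamma$-modules
\[
1\longrightarrow U\longrightarrow\mathcal{D}\longrightarrow\Pic(\Sbar)\longrightarrow0 .
\]
The module $U$ is a direct factor of $\mathcal{O}_{\Sbar,p}^*$. By Hilbert's Theorem 90 for local rings, $H^1(\Gamma',U)=0$ for every open subgroup $\Gamma'$. Hence ${\rm Ext}^1_\Gamma(P,U)=0$ for every permutation module $P$, and so also for $P=\Pic(\Sbar)$. Thus the sequence has an equivariant splitting $s$.

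Let $T$ be the $k$-torus with character lattice $M$, and write $\chi^\mu$ for the character attached to $\mu\in M$. For $\mu=[L_{a,i}-L_{a,j}]$, let $f_{a,ij}\in U$ be the function with divisor $L_{a,i}-L_{a,j}-s(\mu)$. The formulas
\[
x_{a,i}/x_{a,j}=f_{a,ij}\,\chi^{\mu}
\]
define a rational map $\Phi=(x_1,\ldots,x_4):(S\times T)_{\kb}\dashrightarrow(\PP^2)^4$. It is equivariant when $\Gamma$ permutes the twelve coordinates as it permutes the lines.

Let $\psi:(\PP^2)^4\dashrightarrow(\PP^1)^4$ be the projection from $e=(1,1,1)$ in each factor. Let $A\subset B$ be the \'etale $k$-algebras attached to the four triples and to the twelve lines. Then $\psi\circ\Phi$ descends to a map over $k$
\[
S\times T\dashrightarrow{\rm Res}_{A/k}\,\PP(B/A)\simeq{\rm Res}_{A/k}\,\PP^1_A .
\]
The target contains $\Af^4$ as an open set, and $T$ is rational. So it suffices to prove that $\psi\circ\Phi$ is birational over $\kb$.

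\smallskip

{\em Step 3: the equations.} Choose linear forms $\ell_1,\ell_2,\ell_3$ on $\PP^1$ with sum zero, vanishing at $0,1,\infty$ respectively. Put $b_{a,i}=\ell_i(\pi_a(p))$, using fixed homogeneous coordinates for $\pi_a(p)$. These numbers are nonzero, and $\sum_ib_{a,i}=0$.

In the ratio $x_{a,i}x_{a+1,i}/x_{a,j}x_{a+1,j}$ the characters cancel, and so do the divisors $s(\mu)$. Comparing divisors and values at $p$, we get
\[
\frac{x_{a,i}\,x_{a+1,i}}{x_{a,j}\,x_{a+1,j}}=\frac{\ell_i(\pi_a)/b_{a,i}}{\ell_j(\pi_a)/b_{a,j}} .
\]
This has two consequences. First, the field generated by the coordinates of $\Phi$ contains $\pi_1$ and $\pi_4$. These are the pencils of lines through two points of the plane, so they generate $\kb(S)$. The field then contains the characters of $T$ as well, so it is all of $\kb(S\times T)$. Second,
\begin{equation}\label{bilinear}
\sum_{i=1}^3 b_{a,i}\,x_{a,i}\,x_{a+1,i}=0\qquad(a\in\ZZ/4).
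\end{equation}

{\em Step 4: solving them.} Normalize $x_a=t_ae+(1,y_a,0)$, so that $y_1,\ldots,y_4$ are the coordinates of $\psi\circ\Phi$. Write $b_a(x)=\sum_ib_{a,i}x_i$. Since $b_a(e)=0$, the quantities $b_a(x_a)$ and $b_a(x_{a+1})$ depend only on the $y$'s. The equations (\ref{bilinear}) become the linear system
\[
b_a(x_{a+1})\,t_a+b_a(x_a)\,t_{a+1}=-b_{a,1}-b_{a,2}\,y_ay_{a+1}\qquad(a\in\ZZ/4),
\]
whose determinant is
\[
\Delta=\prod_ab_a(x_{a+1})-\prod_ab_a(x_a).
\]
This expression is linear in each $x_a$, so its vanishing does not depend on the normalization.

We evaluate it on $\{p\}\times T$. There $x_1=x_3=u=(u_1,u_2,u_3)$ and $x_2=x_4=u^{-1}=(u_1^{-1},u_2^{-1},u_3^{-1})$, with the $u_i$ arbitrary and nonzero. We obtain
\[
b_1(u^{-1})\,b_2(u)\,b_3(u^{-1})\,b_4(u)-b_1(u)\,b_2(u^{-1})\,b_3(u)\,b_4(u^{-1}).
\]
Take a general point $u$ of the line $b_1(u)=0$. The second term vanishes there. The first does not: the forms $b_2$ and $b_4$ are not proportional to $b_1$, by (\ref{general}), and each equation $b_a(u^{-1})=0$ defines a smooth conic. So $\Delta\neq0$.

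It follows that all $t_a$ lie in $\kb(y_1,\ldots,y_4)$. By Step 3, this field is $\kb(S\times T)$.
\qed

\subsection{Failure of cancellation in dimension three}

Combining the two bounds, we see that Theorem~\ref{main} does not extend to threefolds.

\begin{Example}\rm
Let $P\in k[x]$ be an irreducible cubic whose discriminant $a$ is not a square. By \cite{BCSS}, the surface
\[
y^2-az^2=P(x)
\]
is stably rational. Its standard smooth model $S_P$ is a conic bundle of Picard rank $2$ with $K^2=4$. The singular fibers lie over the roots of $P$ and over infinity. The space $V(S_P)$ is spanned by the differences of their components, so the kernel of the action of $\Gamma$ on it corresponds to the splitting field of $P$.

The surface $S_P$ has two disjoint conjugate sections of self-intersection $-2$. An elementary transformation at a general rational point turns them into two $(-1)$-curves meeting once. Their sum $G$ and the fiber $F$ are nef classes of square zero, so they span the nef cone, and $-K=F+G$ is ample. Thus $S_P$ is birational to a quartic del Pezzo surface.

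Put $X_P=S_P\times\Af^1$. By Theorem~\ref{level}, which in this case recovers the bound of \cite{SB}, the product $X_P\times\Af^1$ is rational. By Proposition~\ref{product}, the threefold $X_P$ is not rational, and its function field determines the splitting field of $P$.
\end{Example}

\begin{Example}\rm
Take $k=\QQ$ and $P=x^3-\ell$, with $\ell$ prime. The hypersurfaces
\[
X_\ell=\{(x,y,z,t)\in\Af^4:\ y^2+3z^2=x^3-\ell\}
\]
are irrational and pairwise not birational over $\QQ$, while every $X_\ell\times\Af^1$ is rational. The action of $\GG_m$ on the last factor has field of invariants $\QQ(X_\ell)$. Hence the one-dimensional split tori form a single conjugacy class in $\Cr_3(\QQ)$, and infinitely many in $\Cr_4(\QQ)$.
\end{Example}

\end{document}
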